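\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\EK}{E_{K_\sigma}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Th}{Th}

\begin{document}
\title[Tightness and complexity]{Tightness with constants and the complexity of subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that subspaces of a reflexive space which is tight with constants are determined, up to isomorphism and finite dimension, by their ultrapowers. As a consequence, isomorphism between subspaces of Tsirelson space is a Borel relation, bireducible with the complete $K_\sigma$ equivalence relation. Up to finite dimension the same holds in every reflexive space with an unconditional basis which is tight with constants. On the other side of the local dichotomy of Ferenczi and Rosendal, we prove that isomorphism between subspaces of $\ell_1$ is a complete analytic equivalence relation.
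\end{abstract}
\maketitle

\section*{Introduction}

W.T.~Gowers proposed in \cite{g} to classify Banach spaces up to passing to a subspace, by classes which record how many isomorphisms there are between the subspaces of a given space. V.~Ferenczi and C.~Rosendal \cite{fr1} extended his list by several dichotomies. One of them says that every Banach space has a subspace which is either \textit{locally minimal}, i.e.\ crudely finitely representable, with a uniform constant, in all its subspaces, or \textit{tight with constants}. A basis $(e_n)$ of $X$ has the latter property if for every subspace $Y$ of $X$ there are intervals $I_1<I_2<\dots$ such that, for each $K$, the space $Y$ does not embed with constant $K$ into $[e_n: n\notin I_K]$. The model example on the first side is $\ell_1$, and on the second it is Tsirelson space $T$. The second side is large. For instance A.~Manoussakis and A.~Pelczar-Barwacz \cite{mp} found in it a reflexive space $\mc X_{cr}$ with an unconditional basis which is quasi-minimal and tight by range.

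Once a space $X$ is placed in the list, one would like to know whether its subspaces can actually be classified. Following B.~Bossard \cite{b}, the difficulty of this task is measured by the position of the isomorphism relation between subspaces of $X$ in the hierarchy of Borel reducibility. We call this position the \textit{complexity of $X$}. It is trivial for $\ell_2$. For universal spaces it is maximal, i.e.\ complete analytic, by a theorem of V.~Ferenczi, A.~Louveau and C.~Rosendal \cite{flr}.

Between these extremes many lower bounds are known. The relation $E_0$ of eventual equality is a lower bound for wide classes of non-Hilbertian spaces \cite{fr0,dfko,a,c,crf,rk}. V.~Ferenczi and E.M.~Galego \cite{fg} obtained the complete $K_\sigma$ equivalence relation $\EK$ as a lower bound for $c_0$ and $\ell_p$, $1\le p<2$, and raised the possibility that the true complexity is maximal. As far as we know, no non-Hilbertian space has been shown to have less than maximal complexity, and the exact value was known neither for $T$ nor for $\ell_1$.

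We determine both values. The case of $T$ comes from a general theorem. Say that $Y$ \textit{almost embeds} into $Z$ if a finite codimensional subspace of $Y$ embeds into $Z$, and that $Y$ and $Z$ are \textit{almost isomorphic} if they have isomorphic finite codimensional subspaces.

\begin{theorem}\label{A}
Let $X$ be a reflexive space with a basis which is tight with constants.
\begin{enumerate}
\item Let $Y,Z$ be subspaces of $X$. Then $Y$ almost embeds into $Z$ iff $Y$ is crudely finitely representable in $Z$. The spaces $Y,Z$ are almost isomorphic iff $Y\oplus\ell_2$ and $Z\oplus\ell_2$ have isomorphic ultrapowers.
\item Almost isomorphism and mutual almost embeddability between subspaces of $X$ are Borel reducible to $\EK$. Neither isomorphism nor mutual embeddability between subspaces of $X$ is a complete analytic equivalence relation.
\item If the basis is unconditional, then almost isomorphism and mutual almost embeddability are Borel bireducible with $\EK$, on the subspaces of any given subspace of $X$.
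\end{enumerate}
\end{theorem}

All three parts apply to $\mc X_{cr}$. Part (2) also gives a negative answer to the question, raised at the end of \cite{fr1}, whether the complete analytic quasi-order can be found among the subspaces of every space without minimal subspaces. In Tsirelson space the word ``almost'' can be dropped.

\begin{theorem}\label{B}
Isomorphism and mutual embeddability between subspaces of $T$ are Borel relations, and both are Borel bireducible with $\EK$.
\end{theorem}

Although $T$ is an asymptotic $\ell_1$ space, $\ell_1$ itself behaves in the opposite way.

\begin{theorem}\label{C}
Isomorphism between subspaces of $\ell_1$ is a complete analytic equivalence relation. Hence every separable space containing $\ell_1$ has maximal complexity.
\end{theorem}

Theorem \ref{A} rests on splitting an ultrapower of a subspace into the subspace itself and a part totally incomparable with it. W.B.~Johnson, J.~Lindenstrauss and G.~Schechtman \cite{jls} used such a splitting for convexified Tsirelson spaces, in their study of uniform homeomorphisms. We observe that tightness with constants provides it for all subspaces at once. The classification then takes place in the compact space of first order theories.

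The spaces in Theorem \ref{C} are kernels of quotient maps from $\ell_1$. As in \cite{flr}, we code an analytic relation by the trees of \cite{lr} and attach $\ell_r$ spaces to their branches. The difficulty is that an operator between two kernels need not extend to $\ell_1$, so it need not induce an operator between the quotients. We show that it still carries martingales in one quotient to martingales in the other, and that an isomorphism preserves the size of their divergence. This develops the weak$^*$ limit argument of J.~Lindenstrauss \cite{l}; see also \cite{kp}, where the Radon--Nikod\'ym property of the quotient is related to the structure of the kernel. We choose quotients in which divergence takes values in an $\ell_2$-sum of $\ell_r$ spaces. They are vector valued relatives of the predual of the James tree space, studied in \cite{ls}.

The first section collects notation and the results we quote. The second and third sections concern spaces tight with constants and contain the proofs of Theorems \ref{A} and \ref{B}. In the fourth section we define the quotient spaces, and in the last one we prove Theorem \ref{C}.

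\section{Preliminaries}

All spaces are real. A \textit{subspace} is closed and, unless called finite dimensional, infinite dimensional. For a finite dimensional space $F$ let $c(F,Z)$ be the infimum of the distortions $\norm{J}\norm{J^{-1}}$ of embeddings $J:F\to Z$. A space $Y$ is \textit{crudely finitely representable} in $Z$ if $c(F,Z)$ is bounded over all finite dimensional $F\subset Y$. In this case $Y$ embeds into an ultrapower of $Z$. Two spaces \textit{have isomorphic ultrapowers} if some ultrapower of the first is isomorphic to some ultrapower of the second, on arbitrary index sets.

We use the basic Fredholm theory of \cite[Section 2.c]{lt}. An operator either is an isomorphism on a finite codimensional subspace (is \textit{upper semi-Fredholm}), or has restrictions of arbitrarily small norm to infinite dimensional subspaces. Strictly singular operators form an ideal, and a strictly singular perturbation of the identity is Fredholm. The space $Y$ almost embeds into $Z$ iff there is an upper semi-Fredholm operator $Y\to Z$. The two spaces are almost isomorphic iff there is a Fredholm operator between them.

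For a separable space $X$ let $\Sub(X)$ be the set of its subspaces. With the $\sigma$-algebra generated by the sets $\{Y: Y\cap O\neq\emptyset\}$, $O$ open, it is a standard Borel space. There are Borel maps $d_n:\Sub(X)\to X$ such that $(d_n(Y))_n$ is dense in the unit ball of $Y$ for every $Y$, see \cite{b,ke}. An equivalence relation $E$ is \textit{Borel reducible} to $F$ if $xEy\Leftrightarrow f(x)Ff(y)$ for some Borel map $f$. An analytic equivalence relation is \textit{complete} if all analytic equivalence relations are Borel reducible to it. The relation $\EK$ is defined on $\prod_{n\geq1}\{0,\dots,n\}$ by
\[
x\,\EK\, y\iff \sup_n|x_n-y_n|<\infty .
\]

\begin{theorem}\label{ros}\cite{r}
Every $K_\sigma$ equivalence relation on a compact metrizable space is Borel reducible to $\EK$.
\end{theorem}

A \textit{sentence} $\varphi$ is an expression without free variables, built from norms of linear combinations of variables by means of continuous functions and of suprema and infima over the unit ball. It assigns a number $\varphi(E)\in[0,1]$ to each Banach space $E$. Fix a uniformly dense sequence $(\varphi_k)$ of sentences and put $\Th(E)=(\varphi_k(E))_k\in[0,1]^\N$. We need the theorems of {\L}o\'s and of Keisler and Shelah in the following form.

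\begin{theorem}\label{ks}\cite[Section 5]{bbhu}
The value of $\Th$ on an ultraproduct $(E_i)_{\mc U}$ is $\lim_{\mc U}\Th(E_i)$. If $\Th(E)=\Th(F)$, then $E$ and $F$ have isometric ultrapowers.
\end{theorem}

Let $\Delta=\{0,1\}^\N$ and $\N_0=\N\cup\{0\}$. We write $x|n$ for the first $n$ terms of a sequence $x$. The next result is a part of the normal form theorem of Louveau and Rosendal.

\begin{theorem}\label{normal}\cite[Theorem 2.4]{lr}
For any analytic equivalence relation $E$ on $\Delta$ there is a tree $\Sigma$ on $\{0,1\}\times\{0,1\}\times\N_0$ such that
\begin{enumerate}
\item $xEy$ iff there is $\alpha\in\N_0^\N$ with $(x|n,y|n,\alpha|n)\in\Sigma$ for all $n$,
\item if $(u,v,s)\in\Sigma$ and $(v,w,t)\in\Sigma$, then $(u,w,s+t)\in\Sigma$.
\end{enumerate}
\end{theorem}

Finally we recall a theorem of Lindenstrauss and Rosenthal.

\begin{theorem}\label{kernel}\cite[Theorem 2.f.8]{lt}
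Two operators from $\ell_1$ onto the same infinite dimensional space, not isomorphic to $\ell_1$, have isomorphic kernels.
\end{theorem}

\section{Local structure of spaces tight with constants}

Let $X$ be a space with a basis $(e_n)$ and put $X_N=[e_n:n\geq N]$. For a finite dimensional space $F$ define
\[
\lambda(F)=\sup_N c(F,X_N).
\]
Dvoretzky's theorem gives $\lambda(\ell_2^d)=1$, and so $\lambda(F)\le\dim F$. Clearly $\lambda(G)\le c(G,F)\lambda(F)$. By a small perturbation we can always assume that the embeddings into $X_N$ have finitely supported range.

\begin{definition}
A Banach space is a \textit{tail space} (for $X$) if $\lambda$ is bounded on its finite dimensional subspaces.
\end{definition}

Hilbert spaces are tail spaces, and so is any space which embeds into a tail space. The following lemma is contained in \cite[Proposition 4.1]{fr1}. We include its short proof.

\begin{lemma}\label{tail}
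If $(e_n)$ is tight with constants, then no subspace of $X$ is a tail space. Hence every operator from a subspace of $X$ into a tail space is strictly singular.
\end{lemma}

\begin{proof}
Otherwise some block sequence spans a tail space. Choose inductively a subsequence $(y_k)$ of it and finitely supported spaces $G_k$, with $y_k<G_k<y_{k+1}$, so that $G_k$ is $C$-isomorphic to $[y_j:j\le k]$ for a fixed $C$. Then $Y=[y_j:j\in\N]$ is $C'$-isomorphic to $G_k+[y_j:j>k]$ for every $k$, where $C'$ depends only on $C$ and the basis constant. Thus $Y$ embeds with constant $C'$ into every $X_N$, which contradicts tightness with constants.
\end{proof}

\begin{lemma}\label{split}
If $X$ is reflexive and $Y$ is a subspace of $X$, then every ultrapower of $Y$ has the form $Y_{\mc U}=Y\oplus Y_0$, where $Y_0$ is a tail space.
\end{lemma}

\begin{proof}
The weak limit along $\mc U$ is a projection of $Y_{\mc U}$ onto the canonical copy of $Y$. Let $Y_0$ be its kernel and let $F\subset Y_0$ be finite dimensional. Choosing representatives of a basis of $F$ we get linear maps $J_i:F\to Y$ with $\lim_{\mc U}\norm{J_if}=\norm f$ and $\lim_{\mc U}J_if=0$ weakly, for all $f\in F$. Fix $N$. The first $N$ coordinates of $J_if$ tend to $0$, uniformly on the unit ball of $F$. Deleting them we get embeddings of $F$ into $X_N$ with distortion tending to $1$. So $\lambda(F)=1$.
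\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(1)]
Assume that $Y$ is crudely finitely representable in $Z$. By Lemma \ref{split} there is an embedding $(A,B):Y\to Z\oplus Z_0$ with $Z_0$ a tail space. If $A$ were not upper semi-Fredholm, it would have very small norm on some subspace of $Y$. Then $B$ would be an isomorphism on this subspace, contrary to Lemma \ref{tail}. So $Y$ almost embeds into $Z$.

Conversely, if $Y$ almost embeds into $Z$, then $Y$ embeds into $Z\oplus\R^k$ for some $k$. The last space is crudely finitely representable in $Z$. Indeed, for any finite dimensional $F\subset Z$ there is a finite codimensional $Z'\subset Z$ with $\norm f\le2\norm{f+z}$ for $f\in F$, $z\in Z'$, and we can add to $F$ any $k$-dimensional subspace of $Z'$.

Assume now that $Y\oplus\ell_2$ and $Z\oplus\ell_2$ have isomorphic ultrapowers. By Lemma \ref{split} there is an isomorphism
\[
\Phi:Y\oplus Y_0\oplus H\to Z\oplus Z_0\oplus H',
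\]
where $Y_0,Z_0$ are tail spaces and $H,H'$ are Hilbert spaces. Let $A:Y\to Z$ and $B:Z\to Y$ be the corresponding matrix entries of $\Phi$ and $\Phi^{-1}$. Then $I_Y-BA$ is the sum of an operator factoring through $Z_0$ and an operator factoring through $H'$. By Lemma \ref{tail} it is strictly singular, so $BA$ is Fredholm. Symmetrically $AB$ is Fredholm. Hence $A$ is Fredholm.

Conversely, if $Y$ and $Z$ are almost isomorphic, then already $Y\oplus\ell_2$ and $Z\oplus\ell_2$ are isomorphic.
\end{proof}

\section{Complexity of spaces tight with constants}

We begin with the upper bound. It is a general fact about the two local relations which appear in Theorem \ref{A}(1).

\begin{proposition}\label{upper}
For any separable space $X$ the following relations on $\Sub(X)$ are Borel reducible to $\EK$.
\begin{enumerate}
\item $Y$ and $Z$ are crudely finitely representable in each other.
\item $Y\oplus\ell_2$ and $Z\oplus\ell_2$ have isomorphic ultrapowers.
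\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $(F_k)$ be a sequence of finite dimensional spaces which is dense in each Banach--Mazur compactum. Then $Y$ is crudely finitely representable in $Z$ iff $\sup_k c(F_k,Z)/c(F_k,Y)<\infty$. The map $Y\mapsto(\log c(F_k,Y))_k$ is Borel, since the infima can be computed on the vectors $d_n(Y)$. It takes values in the compact space $\prod_k[0,\log\dim F_k]$, on which having bounded difference is a $K_\sigma$ relation. Apply Theorem \ref{ros}.

(2) Let $\mc T\subset[0,1]^\N$ be the set of all $\Th(E)$, where $E$ is a Banach space. For $C\in\N$ let $R_C$ be the set of pairs $(\Th(E),\Th(F))$ such that there is an isomorphism of $E$ onto $F$ of distortion at most $C$. Taking ultraproducts we see from Theorem \ref{ks} that $\mc T$ and all $R_C$ are compact. Compositions of compact relations are compact, so the equivalence relation $R$ on $\mc T$ generated by $\bigcup_CR_C$ is $K_\sigma$.

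We claim that $\Th(E)\,R\,\Th(F)$ iff $E$ and $F$ have isomorphic ultrapowers. The ``if'' part is clear, as a space and its ultrapowers have the same value of $\Th$. For the converse note that two spaces have isomorphic ultrapowers whenever they are isomorphic, and also whenever $\Th$ agrees on them. So it is enough to check that having isomorphic ultrapowers is transitive. Let $E_{\mc U}\simeq G_{\mc V}$ and $G_{\mc V'}\simeq F_{\mc U'}$. By Theorem \ref{ks} the spaces $G_{\mc V}$ and $G_{\mc V'}$ have isometric ultrapowers. Hence $E_{\mc U}$ and $F_{\mc U'}$ have isomorphic ultrapowers, and an iterated ultrapower is an ultrapower. This proves the claim.

The map $Y\mapsto\Th(Y\oplus_2\ell_2)$ is Borel, because the suprema and infima in a sentence can be taken over a countable dense set obtained from the vectors $d_n(Y)$. Apply Theorem \ref{ros} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2)]
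The first assertion follows from Theorem \ref{A}(1) and Proposition \ref{upper}. In particular both ``almost'' relations are Borel.

A space almost isomorphic to $Y$ is isomorphic to some $Y\oplus\R^k$ or to a subspace of $Y$ of some finite codimension $k$. All subspaces of codimension $k$ are isomorphic. So each class of almost isomorphism contains only countably many isomorphism classes.

Next let $A:Y\to Z$ and $B:Z\to Y$ be upper semi-Fredholm. If both are Fredholm, then $Y,Z$ are almost isomorphic. Otherwise $ABA$ and $BAB$ have ranges of infinite codimension, and suitable finite rank perturbations of them are embeddings. So each class of mutual almost embeddability contains only countably many classes of mutual embeddability.

It remains to show that $E$ is not complete whenever it is contained in a Borel equivalence relation $F$ with countably many $E$-classes in each $F$-class. Consider the relation $G$ on linear orders of $\N$ which identifies isomorphic well-orders and puts all other orders in one class. It is analytic and has $\aleph_1$ classes, and by the boundedness theorem it has no perfect set of inequivalent elements. Suppose that $f$ reduces $G$ to $E$. The preimage of $F$ under $f$ is a Borel equivalence relation containing $G$, so by Silver's dichotomy it has countably many classes (see \cite{ke,ka} for both theorems). Each of them contains countably many $G$-classes, a contradiction.
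\end{proof}

For the lower bound we join a finite dimensional space with large $\lambda$ to its best copy in a remote tail of $X$ by a path of graphs.

\begin{proposition}\label{lower}
Assume that $(e_n)$ is 1-unconditional and that no $X_N$ is a tail space. Then there is a Borel map $x\mapsto Y_x$ from $\prod_n\{0,\dots,n\}$ to $\Sub(X)$ such that
\begin{enumerate}
\item if $x\,\EK\,y$, then $Y_x$ and $Y_y$ are isomorphic,
\item if $Y_x$ is crudely finitely representable in $Y_y$, then $\sup_n(x_n-y_n)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We need two more properties of $\lambda$. Placing copies of three spaces on successive supports gives
\begin{equation}\label{three}
\lambda(G_1\oplus_\infty G_2\oplus_\infty G_3)\le3\max_i\lambda(G_i).
\end{equation}
Moreover, for each $d$ there is $N(d)$ such that $\lambda(G)\le2$ whenever $G\subset X_{N(d)}$ and $\dim G\le d$. Indeed, if spaces $G_j\subset X_{N_j}$ with $N_j\to\infty$ converge to $G$ in a Banach--Mazur compactum, then $\lambda(G)=1$, and so $\lambda(G_j)\to1$.

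We define integers $1=M_1<M_2<\dots$ by induction. Given $M_n$, choose a finitely supported space $F_n\subset X_{M_n}$ with $\lambda_n:=\lambda(F_n)\geq2^nM_n$. Choose a linear map $J_n$ from $F_n$ into $X_{N(\dim F_n)}$, with finitely supported range lying after the support of $F_n$, such that
\[
\frac{\norm f}{2\lambda_n}\le\norm{J_nf}\le\norm f,\qquad f\in F_n.
\]
Let $M_{n+1}$ exceed the support of $J_nF_n$. For $0\le k\le n$ put
\[
t=\frac{2^kM_n}{\lambda_n}\in\Big[\frac1{\lambda_n},1\Big],\qquad F_n^k=\{tf+J_nf:\ f\in F_n\}.
\]
By unconditionality
\[
t\norm f\le\norm{tf+J_nf}\le2\norm f,\qquad \norm{J_nf}\le\norm{tf+J_nf}\le3t\lambda_n\norm{J_nf}.
\]
Since $\lambda(F_n)=\lambda_n$ and $\lambda(J_nF_n)\le2$, it follows that
\begin{equation}\label{path}
2^{k-1}M_n\le\lambda(F_n^k)\le6\cdot2^kM_n .
\end{equation}
Let $Y_x$ be the closed span of the spaces $F_n^{x_n}$, $n\in\N$. For each open set $O$ the condition $Y_x\cap O\neq\emptyset$ is open in $x$, so the map is Borel.

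If $x\,\EK\,y$, multiply the coordinates in the support of $F_n$ by $2^{y_n-x_n}$, for each $n$. This defines an automorphism of $X$ which maps $Y_x$ onto $Y_y$, and proves (1).

To prove (2), assume that each $F_n^{x_n}$ is $C$-isomorphic to some $G\subset Y_y$. Let $G_1,G_2,G_3$ be the projections of $G$ onto the intervals $[1,M_n)$, $[M_n,M_{n+1})$ and $[M_{n+1},\infty)$. Then $\lambda(G_1)\le M_n$, $G_2\subset F_n^{y_n}$ and $\lambda(G_3)\le2$. The space $G$ embeds into $G_1\oplus_\infty G_2\oplus_\infty G_3$ with distortion at most $3$. By \eqref{three} and \eqref{path},
\[
2^{x_n-1}M_n\le C\lambda(G)\le 9C\cdot6\cdot2^{y_n}M_n .
\]
Thus $2^{x_n-y_n}\le108C$ for all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(3)]
The upper bound is given by part (2). Any subspace of $X$ contains an isomorphic copy of a block subspace $X'$, and after renorming the basis of $X'$ is 1-unconditional. A tail space for $X'$ is a tail space for $X$. So by Lemma \ref{tail} we can apply Proposition \ref{lower} to $X'$. The resulting map reduces $\EK$ to every equivalence relation lying between isomorphism and mutual crude finite representability, in particular to both relations in question.
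\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The space $T$ is reflexive, and its basis $(t_n)$ is unconditional and tight with constants \cite[Proposition 4.2]{fr1}. By Theorem \ref{A} it suffices to show that every subspace $Y$ of $T$ is isomorphic to its hyperplanes.

By \cite{cjt}, if $(y_n)$ is a normalized block sequence with $y_n$ supported in $(p_n,p_{n+1}]$, then $[y_n]$ is complemented in $T$, and $(y_n)$ is equivalent to $(t_{k_n})$ for any choice of $k_n\in(p_n,p_{n+1}]$. Suppose that for each $n$ there is an integer $k_n$ strictly between the supports of $y_n$ and $y_{n+1}$. Then both $(y_n)$ and $(y_{n+1})$ are equivalent to $(t_{k_n})$, so $[y_n]$ is isomorphic to its hyperplanes. The space $Y$ contains a small perturbation of such a sequence. Hence $Y$ has a complemented subspace isomorphic to its hyperplanes, and the same then holds for $Y$.
\end{proof}

\section{Definition of the space $W$}

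For a finite or infinite sequence $u$ of zeros and ones put
\[
r(u)=\frac32+\sum_iu_i4^{-i}\in\Big[\frac32,2\Big).
\]
The function $r$ is one-to-one on $\Delta$. Since $0\le r(z)-r(z|n)\le4^{-n}$, we have
\begin{equation}\label{exp}
\norm f_{r(z)}\le\norm f_{r(z|n)}\le2\norm f_{r(z)}\qquad\text{for }z\in\Delta,\ f\in\R^n .
\end{equation}

Let $\Theta$ be the set of \textit{nodes} $\tau=(i,u,s,\sigma)$, where $i\in\N$, $u,\sigma\in\{0,1\}^n$ and $s\in\N_0^n$ for some $n\geq1$. We call $|\tau|=n$ the level of $\tau$. Put $\tau\le\tau'$ if the two nodes have the same $i$ and the three sequences of $\tau'$ extend those of $\tau$. The \textit{cone} over $\tau$ is the set $\{\tau':\tau'\geq\tau\}$. A \textit{segment} is a non-empty chain which contains all nodes lying between any two of its elements. A \textit{branch} is an infinite downward closed chain. It has the form $b=(i,z,\beta,\omega)$ with $z,\omega\in\Delta$ and $\beta\in\N_0^\N$. We write $b|n$ for its node at level $n$, and $r(b)=r(z)$.

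We work in the space $\Omega=\prod_{\tau\in\Theta}\R^{|\tau|}$ with the product topology. For $\xi\in\Omega$ and $\tau=(i,u,s,\sigma)$ put $|\xi|_\tau=\norm{\xi(\tau)}_{r(u)}$. For a branch $b$ and $f\in\ell_{r(b)}$ let $b\otimes f\in\Omega$ take the value $f|n$ at $b|n$, for each $n$, and vanish outside $b$.

\begin{definition}
An \textit{atom} is a pair $a=(\mc P,\eta)$, where $\mc P$ is a partition of $\Theta$ into segments and $\eta\in\Omega$, such that
\begin{enumerate}
\item $\eta(\tau)$ is an initial part of $\eta(\tau')$ whenever $\tau<\tau'$ lie in the same $I\in\mc P$,
\item $\sum_{I\in\mc P}m_I^2\le1$, where $m_I=\sup_{\tau\in I}|\eta|_\tau$.
\end{enumerate}
\end{definition}

Identify $\mc P$ with an equivalence relation, i.e.\ with a point of $\{0,1\}^{\Theta\times\Theta}$. Condition (2) says that $\sum|\eta|_\tau^2\le1$ over every finite set of pairwise inequivalent nodes. Thus all the conditions are closed, and the atoms form a compact metrizable space $\mc A$. Let
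\[
\mc B=\Big\{\int_{\mc A}\eta\,d\mu(a):\ \mu\text{ is a Borel probability on }\mc A\Big\}.
\]
Here and below integrals in $\Omega$ are taken coordinatewise. The set $\mc B$ is compact, convex and symmetric, so it is the unit ball of a Banach space $\widetilde W\subset\Omega$. We define $W$ as the closure in $\widetilde W$ of the finitely supported vectors.

\begin{remark}\label{basic}
a) We have $|\xi|_\tau\le\norm\xi$, and by \eqref{exp} also $\norm{b\otimes f}\le2\norm f_{r(b)}$.

b) The restriction to a downward closed subset of $\Theta$, or to the complement of such a set, is a contraction. Indeed, after refining the partition it takes atoms to atoms. It follows that the norm of a vector supported in a downward closed set depends only on the order of this set and on the sequences $u$ at its nodes.

c) If vectors $\xi_j$ are supported in the cones over pairwise incomparable nodes, then $\norm{\sum_j\xi_j}\le(\sum_j\norm{\xi_j}^2)^{1/2}$. To see this, note that $\ell_2$-convex combinations of atoms supported in these cones are atoms, and integrate with respect to a product measure.

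d) The norm is lower semicontinuous on $\Omega$. Hence $\norm{\int g\,d\mu}\le\int\norm g\,d\mu$ for any norm bounded Borel map $g$ with values in $\widetilde W$.

e) Fix finite downward closed sets increasing to $\Theta$, and let $P_k$ be the restrictions to them. By b) we have
\[
\dist(\xi,W)=\lim_k\norm{\xi-P_k\xi},\qquad\xi\in\widetilde W .
\]
By d) and dominated convergence, if $g$ takes values in $W$, then $\int g\,d\mu\in W$.
\end{remark}

The next lemma identifies $\widetilde W/W$. It is an analogue of the description of the dual of the James tree space in \cite{ls}.

\begin{lemma}\label{defect}
For any $\xi\in\widetilde W$ and any branch $b$ the vectors $\xi(b|n)$ converge coordinatewise to some $\xi(b)\in\ell_{r(b)}$. The formula $D\xi=(\xi(b))_b$ defines an operator $D:\widetilde W\to(\sum_b\ell_{r(b)})_{\ell_2}$ with
\[
\norm{D\xi}\le\dist(\xi,W)\le2\norm{D\xi}.
\]
\end{lemma}

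\begin{proof}
Let $a=(\mc P,\eta)$ be an atom. If the branch $b$ contains an infinite segment $I\in\mc P$, let $\eta^b$ be the restriction of $\eta$ to $I$ and put $m_b(a)=m_I$. Otherwise put $\eta^b=0$ and $m_b(a)=0$. In both cases $\eta^b$ agrees outside a finite set with $b\otimes f_b(a)$, for a unique $f_b(a)\in\ell_{r(b)}$, and $\norm{f_b(a)}\le m_b(a)$. Moreover $\eta(b|n)\to f_b(a)$ coordinatewise. In the second case this holds because $b$ passes through infinitely many segments, whose numbers $m_I$ tend to $0$.

We have $\sum_bm_b(a)^2\le1$ and $\eta=\eta^{0}+\sum_b\eta^b$, where $\eta^0$ is the restriction of $\eta$ to the union of the finite segments. By square summability of $(m_I)$, an atom supported on finite segments belongs to $W$. So $\eta^0\in W$. All these objects are Borel functions of $a$.

Let $\xi=\int\eta\,d\mu$ and put $c_b=\int m_b\,d\mu$. By Minkowski's inequality $\sum_bc_b^2\le1$. By dominated convergence $\xi(b)=\int f_b\,d\mu$ exists, and $\norm{\xi(b)}\le c_b$. Thus $D$ is a contraction. It vanishes on $W$, which gives the first inequality.

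For the second one fix a finite set $B$ of branches and write
\[
\eta=\Big(\eta^0+\sum_{b\in B}\big(\eta^b-b\otimes f_b(a)\big)\Big)+\sum_{b\in B}b\otimes f_b(a)+\sum_{b\notin B}\eta^b .
\]
The integral of the first term lies in $W$, by Remark \ref{basic}\,e). The integral of the second term is $\sum_{b\in B}b\otimes\xi(b)$. Deleting the levels below one at which the branches of $B$ have separated, we see from Remark \ref{basic}\,a),\,c) that its distance to $W$ is at most $2\norm{D\xi}$.

Let $\zeta$ be the integral of the third term and fix $n$. The restriction of $\zeta$ to the levels below $n$ lies in $W$, being an integral of atoms supported on finite segments. For a node $\tau$ at level $n$ put
\[
m_\tau(a)=\Big(\sum_{b\notin B,\ \tau\in b}m_b(a)^2\Big)^{1/2}.
\]
The restriction of $\zeta$ to the cone over $\tau$ has norm at most $\int m_\tau\,d\mu$. By Remark \ref{basic}\,c),
\[
\dist(\zeta,W)^2\le\sum_{|\tau|=n}\Big(\int m_\tau\,d\mu\Big)^2=\iint\sum_{|\tau|=n}m_\tau(a)m_\tau(a')\,d\mu(a)\,d\mu(a').
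\]
The integrand is at most $1$, and as $n\to\infty$ it tends to $\sum_{b\notin B}m_b(a)m_b(a')$. Indeed, this is clear for finitely supported families $(m_b)$, and the map $(m_b)_b\mapsto(m_\tau)_{|\tau|=n}$ is 1-Lipschitz for the $\ell_2$ norms. For a fixed $a$ the limit is a countable sum, and its integral over $a'$ equals $\sum_{b\notin B}m_b(a)c_b$. Only countably many $c_b$ are non-zero, so integrating over $a$ we obtain
\[
\dist(\zeta,W)^2\le\sum_{b\notin B}c_b^2 .
\]
The right hand side is arbitrarily small for a suitable $B$, which ends the proof.
\end{proof}

\section{Complexity of $\ell_1$}

Fix an analytic equivalence relation $E$ on $\Delta$ and a tree $\Sigma$ given by Theorem \ref{normal}. For $x\in\Delta$ put
\[
\Theta_x=\{\tau=(i,u,s,\sigma)\in\Theta:\ (u,x||\tau|,s)\in\Sigma\}.
\]
This set is downward closed. It contains a branch of the form $(i,z,\beta,\omega)$ iff $zEx$. Let $W_x$ consist of the vectors of $W$ supported in $\Theta_x$.

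Let $\Lambda$ be the countable set of finitely supported vectors with rational coordinates in the unit ball of $W$, and put $\Lambda_x=\Lambda\cap W_x$. Define $Q:\ell_1(\Lambda)\to W$ by $Qe_\xi=\xi$. As $\Lambda_x$ is dense in the unit ball of $W_x$, the operator $Q$ maps the open unit ball of $\ell_1(\Lambda_x)$ onto that of $W_x$. We define
\[
Y_x=\ell_1(\Lambda_x)\cap\ker Q .
\]
The space $Y_x$ is infinite dimensional, as it contains all $e_\xi+e_{-\xi}$ with $\xi\in\Lambda_x$. It meets the open ball with center $g$ and radius $\e$ iff $\norm{g-g'}+\norm{Qg'}<\e$ for some finitely supported $g'\in\ell_1(\Lambda_x)$. This condition is open in $x$, so $x\mapsto Y_x$ is a Borel map into $\Sub(\ell_1(\Lambda))$. Theorem \ref{C} will follow once we show that $xEy$ iff $Y_x$ and $Y_y$ are isomorphic.

We fix some notation for families $(a_\sigma)$ indexed by finite sequences of zeros and ones. Let $\sigma^-$ be $\sigma$ without its last term, and let $[\sigma]\subset\Delta$ be the cylinder of $\sigma$. The set $\Delta$ carries the usual product measure. For $k\geq|\sigma|$ let $a_\sigma^{(k)}$ be the mean of $a_\rho$ over the extensions $\rho$ of $\sigma$ of length $k$. The family is a \textit{martingale} if $a_\sigma^{(k)}=a_\sigma$ for all $\sigma$ and $k$.

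Fix a free ultrafilter on $\N$, and let $\lim^*_k$ denote the weak$^*$ limit along it in $\ell_1(\Lambda_x)=c_0(\Lambda_x)^*$. For any bounded family in $\ell_1(\Lambda_x)$ the vectors
\[
a_\sigma^\infty=\lim\nolimits^*_k a_\sigma^{(k)}
\]
form a bounded martingale. Recall that $\ell_1$ has the Radon--Nikod\'ym property. So for any bounded martingale $(A_\sigma)$ in $\ell_1$ the functions $\omega\mapsto A_{\omega|n}$ converge in norm, almost everywhere and in mean \cite[Chapter V]{du}.

\begin{lemma}\label{mart}
For each $x\in\Delta$ there is a martingale of operators $w_\sigma:\ell_{r(x)}\to W_x$ with $\norm{w_\sigma}\le2$ and
\begin{equation}\label{sep}
\norm{w_\sigma f-w_{\sigma^-}f}\geq\tfrac12\norm{f|n}_{r(x)}\qquad\text{for }|\sigma|=n\geq1,\ f\in\ell_{r(x)} .
\end{equation}
In particular $W_x$ is not isomorphic to $\ell_1$.
\end{lemma}

\begin{proof}
Since $xEx$, there is $\beta$ such that all branches $b_\omega=(1,x,\beta,\omega)$, $\omega\in\Delta$, lie in $\Theta_x$. Let $w_\sigma f$ be the mean of $b_\omega\otimes f$ over $\omega\in[\sigma]$. This is a martingale, and $\norm{w_\sigma}\le2$.

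For $k>|\sigma|$ the part of $w_\sigma f$ on the levels below $k$ is finitely supported. The remaining part is a sum of $2^{k-|\sigma|}$ vectors of norm at most $2^{|\sigma|-k+1}\norm f$, supported in cones over distinct nodes of level $k$. By Remark \ref{basic}\,c) its norm tends to $0$ as $k\to\infty$. Thus $w_\sigma f\in W_x$.

Finally, $w_\sigma f-w_{\sigma^-}f$ takes the value $\frac12f|n$ at the node $(1,x|n,\beta|n,\sigma)$, which gives \eqref{sep}.
\end{proof}

\begin{proposition}\label{positive}
If $xEy$, then $Y_x$ and $Y_y$ are isomorphic.
\end{proposition}

\begin{proof}
Take $\alpha$ as in Theorem \ref{normal}(1). By Theorem \ref{normal}(2) the map
\[
\tau=(i,u,s,\sigma)\mapsto(i,u,s+\alpha||\tau|,\sigma)
\]
is an order isomorphism of $\Theta_x$ onto a downward closed subset of $\Theta_y$, and it does not change $u$. By Remark \ref{basic}\,b) the space $W_x$ is isometric to a complemented subspace of $W_y$. By symmetry $W_y$ is isometric to a complemented subspace of $W_x$. Splitting the nodes according to the parity of $i$ shows that each of the two spaces is isomorphic to its square. Hence $W_x\simeq W_y$ by Pe{\l}czy\'nski's decomposition method. Lemma \ref{mart} and Theorem \ref{kernel} finish the proof.
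\end{proof}

\begin{proposition}\label{negative}
If $Y_x$ is isomorphic to a complemented subspace of $Y_y$, then $xEy$.
\end{proposition}

\begin{proof}
Let $U:Y_x\to Y_y$ and $V:Y_y\to Y_x$ be operators with $VU=I$. Fix a quotient map $q:\ell_1\to\ell_{r(x)}$. By the lifting property of $\ell_1$ there are operators $L_\sigma:\ell_1\to\ell_1(\Lambda_x)$ with $\norm{L_\sigma}\le3$ and $QL_\sigma=w_\sigma q$. As $(w_\sigma)$ is a martingale, $L_\sigma-L_\sigma^{(k)}$ takes values in $Y_x$.

We shall use $U$ to transfer $(w_\sigma q)$ to a martingale in $W_y$. Then we show that the divergence of the new martingale at a vector $v$ is comparable with $\norm{qv}$.

\medskip
\textbf{1st step: the new martingale.} For $v\in\ell_1$ put
\[
N_\sigma v=\lim\nolimits^*_kU\big(L_\sigma v-L_\sigma^{(k)}v\big)\in\ell_1(\Lambda_y).
\]
These are linear operators of norm at most $6\norm U$. Averaging over the extensions of $\sigma$ of length $k$ gives $N_\sigma^{(k)}v=\lim^*_mU(L_\sigma^{(k)}v-L_\sigma^{(m)}v)$. Therefore
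\begin{equation}\label{transfer}
N_\sigma v-N_\sigma^{(k)}v=U\big(L_\sigma v-L_\sigma^{(k)}v\big)\in Y_y .
\end{equation}
It follows that $M_\sigma=QN_\sigma$ is a bounded martingale of operators from $\ell_1$ to $W_y$.

Each coordinate of $(M_\sigma v)_\sigma$ is a bounded real martingale. Using a countable dense set of vectors $v$, we see that for almost every $\omega\in\Delta$ the coordinatewise limit $M_\omega v=\lim_nM_{\omega|n}v$ exists for all $v$. It defines an operator $M_\omega:\ell_1\to\widetilde W$ of norm at most $6\norm U$, whose values are supported in $\Theta_y$. The vector $M_\sigma v$ is the mean of $M_\omega v$ over $[\sigma]$.

\medskip
\textbf{2nd step.} \textit{If $qv=0$, then $M_\omega v\in W$ for almost every $\omega$.}

In this case $L_\sigma v\in Y_x$ for all $\sigma$. So $a_\sigma=UL_\sigma v$ is a bounded family in $Y_y$, and $N_\sigma v=a_\sigma-a_\sigma^\infty$. Hence $M_\sigma v=-Qa_\sigma^\infty$. The martingale $(a_\sigma^\infty)$ converges in norm almost everywhere, and thus so does $(M_\sigma v)$.

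\medskip
\textbf{3rd step.} \textit{For any $v\in\ell_1$ we have, for almost every $\omega$,}
\[
\dist(M_\omega v,W)\geq\frac{\norm{qv}}{16\norm V}.
\]

By the density theorem it is enough to prove this inequality for the mean of the left hand side over an arbitrary cylinder $[\sigma_0]$. Let $\e$ be any number greater than this mean. Below we consider only sequences $\sigma$ extending $\sigma_0$, and $\mathbb E_n$ denotes the mean over those of length $n$.

By Remark \ref{basic}\,e) there is $j$ such that the mean of $\norm{M_\omega v-P_jM_\omega v}$ over $[\sigma_0]$ is less than $\e$. By Remark \ref{basic}\,d) this mean bounds $\mathbb E_n\norm{M_\sigma v-P_jM_\sigma v}$ for every $n$. The martingale $(P_jM_\sigma v)$ is bounded and finite dimensional, so it converges in mean. Hence there is $m\geq|\sigma_0|$ such that
\[
\mathbb E_n\norm{M_\sigma v-P_jM_{\sigma|m}v}<\e\qquad\text{for all }n\geq m .
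\]

For $|\sigma|\geq m$ choose $g_\sigma,h_\sigma\in\ell_1(\Lambda_y)$, with $g_\sigma$ depending only on $\sigma|m$, so that
\[
Qg_\sigma=P_jM_{\sigma|m}v,\qquad Qh_\sigma=M_\sigma v-Qg_\sigma,\qquad\norm{h_\sigma}\le2\norm{Qh_\sigma}.
\]
Then $\mathbb E_n\norm{h_\sigma}\le2\e$ for all $n\geq m$, and $y_\sigma=N_\sigma v-g_\sigma-h_\sigma$ is a bounded family in $Y_y$. Since $g_\sigma^{(k)}=g_\sigma$, formula \eqref{transfer} reads
\[
U\big(L_\sigma v-L_\sigma^{(k)}v\big)=\big(y_\sigma-y_\sigma^{(k)}\big)+\big(h_\sigma-h_\sigma^{(k)}\big).
\]
In particular $h_\sigma-h_\sigma^{(k)}\in Y_y$. Put $a_\sigma=L_\sigma v-Vy_\sigma$. Applying $V$ to the last equality we get
\[
a_\sigma-a_\sigma^{(k)}=V\big(h_\sigma-h_\sigma^{(k)}\big).
\]
For $k\geq n\geq m$ the mean $\mathbb E_n$ of the norm of the right hand side is at most $4\e\norm V$. By weak$^*$ lower semicontinuity of the norm,
\[
\mathbb E_n\norm{a_\sigma-a_\sigma^\infty}\le4\e\norm V\qquad\text{for all }n\geq m .
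\]
Now $Qa_\sigma=w_\sigma qv$, because $Vy_\sigma\in\ker Q$. So for $n>m$, by \eqref{sep},
\[
\tfrac12\norm{(qv)|n}_{r(x)}\le\mathbb E_n\norm{a_\sigma-a_{\sigma^-}}\le\mathbb E_n\norm{a_\sigma^\infty-a_{\sigma^-}^\infty}+8\e\norm V .
\]
The martingale $(a_\sigma^\infty)$ converges in mean. Letting $n\to\infty$ we obtain $\norm{qv}\le16\e\norm V$, as required.

\medskip
\textbf{Conclusion.} Choose one $\omega$ for which the 2nd step holds on a countable dense subset of $\ker q$ and the 3rd step holds on a countable dense subset of $\ell_1$. By continuity and Lemma \ref{defect} the operator $DM_\omega$ vanishes on $\ker q$, and
\[
\norm{DM_\omega v}\geq\frac{\norm{qv}}{32\norm V}\qquad\text{for all }v\in\ell_1 .
\]
So it induces an isomorphic embedding $J$ of $\ell_{r(x)}$ into the $\ell_2$-sum of the spaces $\ell_{r(b)}$, where $b$ runs over the branches of $\Theta_y$. By separability only countably many summands are involved.

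Suppose that $r(b)\neq r(x)$ for all these branches. Then the composition of $J$ with the projection onto any finite set of summands is strictly singular. A gliding hump argument gives a copy of $\ell_2$ in $\ell_{r(x)}$, which is impossible as $r(x)<2$. Hence $\Theta_y$ has a branch $(i,z,\beta,\omega')$ with $r(z)=r(x)$. This means that $z=x$ and $xEy$.
\end{proof}

Propositions \ref{positive} and \ref{negative} show that $x\mapsto Y_x$ reduces $E$ to isomorphism between subspaces of $\ell_1$. Since $E$ was arbitrary, this proves Theorem \ref{C}. They also give the following.

\begin{corollary}
Mutual complemented embeddability between subspaces of $\ell_1$ is a complete analytic equivalence relation. There is a subspace of $\ell_1$ whose isomorphism class in $\Sub(\ell_1)$ is not Borel.
\end{corollary}

\begin{proof}
The same map reduces $E$ to mutual complemented embeddability. For the second assertion take $E$ with a class which is not Borel.
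\end{proof}

\begin{remark}
Our arguments do not determine the complexity of $c_0$, nor of $\ell_p$ for $1<p<\infty$, $p\neq2$. The reduction above depends on the lifting property of $\ell_1$, and Lemma \ref{tail} fails in any space containing $c_0$ or $\ell_p$.
\end{remark}

\end{document}
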